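\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{propintro}[thmintro]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\RigDA}{RigDA}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathfrak X}
\newcommand{\CC}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}

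\title{De Rham cohomology of the generic fibre\\ of a special formal scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the generic fibre of a quasi-compact separated special formal scheme over a $p$-adic discrete valuation ring with perfect residue field has finite-dimensional de Rham cohomology. No algebraizability is assumed, so the result covers every subspace of an open polydisc defined by bounded power series. This is the $p$-adic counterpart of Berkovich's finiteness theorem in \'etale cohomology, and it extends Grosse-Kl\"onne's theorem on tubes. More precisely, the motive of such a space stops changing once the radius is close enough to $1$. The proof combines Gabber's method of uniformization with an excision theorem for polyhedral parts of a semistable formal scheme.
\end{abstract}

\tableofcontents

\section{Introduction}

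This article is about the cohomology of $p$-adic analytic spaces defined by bounded power series. Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$, with ring of integers $\OO$, uniformizer $\pi$ and perfect residue field $k$. An $\OO$-algebra is \emph{special} if it is a quotient of some $\OO\langle \xi_1,\dots,\xi_m\rangle[[T_1,\dots,T_n]]$, with the $(\pi,T)$-adic topology. A formal scheme $\XX$ built from such algebras has a rigid generic fibre $\XX_\eta$, constructed by Berthelot (see \cite[\S7]{dJ95}). The tubes of rigid cohomology, the Milnor fibres of formal power series and the deformation spaces of Galois representations all arise in this way. These spaces are usually not quasi-compact. Their \'etale cohomology with finite coefficients of order prime to $p$ is nevertheless finite: Berkovich proved this for completions of schemes of finite type in \cite{Be96}, and in general in \cite{Be15}. Our aim is to prove the corresponding statement in de Rham cohomology.

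The cases known so far are those in which the space extends beyond its boundary. Grosse-Kl\"onne \cite[Theorem A]{GK} proved finiteness for the complement, in a smooth quasi-compact dagger space, of a quasi-compact open subspace and a closed analytic subspace. As he points out, this applies to a smooth closed subspace of an open polydisc when the embedding extends to a larger radius. Vezzani \cite{Ve18} gave a motivic proof for smooth quasi-compact spaces, which works over any non-archimedean field of mixed characteristic. In residue characteristic zero, resolution of singularities makes a generically smooth affine special formal scheme \'etale locally algebraizable after a modification, as observed by Nicaise \cite{Ni}. In residue characteristic $p$, finiteness was to our knowledge open even for a smooth hypersurface defined by one series in $\mathbb Z_p[[T_1,\dots,T_n]]$.

To state the result, let $A$ be special and let $U$ be a scheme of finite type over $A[1/p]$. We write $U^{\an}$ for its analytification over $(\Spf A)_\eta$. For a smooth space, $H^*_{\dR}$ denotes overconvergent de Rham cohomology. For a smooth Stein space this is the cohomology of the complex of global holomorphic forms. The extension to singular spaces is recalled below.

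\begin{thmintro}\label{A}
Let $X$ be either the generic fibre of a quasi-compact separated special formal $\OO$-scheme, or the analytification of a separated scheme of finite type over $A[1/p]$ with $A$ special. Then
\[\dim_K \bigoplus_i H^i_{\dR}(X)<\infty .\]
If $X$ is smooth, its rational motive $M(X)$ is compact, hence dualizable.
\end{thmintro}

In particular the theorem applies to the generic fibre of every complete Noetherian local $\OO$-algebra with residue field $k$, and to its smooth locus.

We now explain the proof. Choose an ideal of definition $\mathcal J$ of $\XX$ containing $\pi$. The space $X=\XX_\eta$ is the increasing union, as the rational number $\eps\in(0,1]$ tends to $0$, of the quasi-compact open subspaces
\[X_\eps=\{\,|g|\le|\pi|^\eps \text{ for all } g\in\mathcal J\,\}.\]
Finiteness is known for these, at least when they are smooth. We show that their cohomology is eventually constant.

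\begin{thmintro}\label{B}
Let $\XX$ be a quasi-compact separated special formal $\OO$-scheme. There is $\eps_0>0$ such that, for $\eps\le\eps_0$, restriction from $X$ to $X_\eps$ is an isomorphism in every cohomology theory represented by a rational rigid analytic motive over $K$. If $X$ is smooth, then $M(X_\eps)\xrightarrow{\sim}M(X)$.
\end{thmintro}

For instance, let $X$ be a smooth subspace of the open unit polydisc defined by bounded series, and let $\rho<1$ be close to $1$. Then every closed form on $X\cap\{|T_i|<\rho\}$ extends to a closed form on $X$ up to an exact form, and a closed form on $X$ is exact as soon as its restriction is. This is an analogue of the conic structure of a real algebraic set at infinity.

The first step reduces the geometry of $\XX$ to that of the standard semistable scheme.

\begin{propintro}\label{C}
Let $A$ be special with ideal of definition $J\ni\pi$, and let $Y$ be a normal integral $A$-scheme of finite type, flat over $\OO$. \'Etale locally near $V(J)$, the scheme $Y$ has a projective alteration whose $J$-adic completion is locally \'etale over the completion of some $\Spec\OO'[x_1,\dots,x_d]/(x_1\cdots x_r-\pi')$ along a monomial in $x_1,\dots,x_r$. Here $\OO'$ is the ring of integers of a finite extension of $K$, and $\pi'$ is a uniformizer.
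\end{propintro}

The method here is Gabber's, from his proof of weak local uniformization \cite[Exp.~III, V, IX]{ILO}, on which \cite{Be15} also relies. Regularity and normal crossings are not enough for us, since an equation such as $\pi=ux^p$, with $u$ a formal unit, gives no control in residue characteristic $p$. We need a reduced special fibre, so we give the argument in full.

On the alteration, $X_\eps$ becomes a subspace defined by one linear inequality on the valuations of $x_1,\dots,x_r$. These valuations range over a simplex $\Delta$, and the second step is the following excision theorem.

\begin{propintro}\label{D}
Let $\mathfrak W$ be quasi-compact, separated and \'etale over $\Spf\OO\langle x_1,\dots,x_d\rangle/(x_1\cdots x_r-\pi)$. If two rational convex polytopes $P'\subset P\subset\Delta$ meet the same closed faces of $\Delta$, then the inclusion of their inverse images in $\mathfrak W_\eta$ is an isomorphism on motives.
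\end{propintro}

A limiting case says that the tube of a closed stratum and the tube of its open part have the same cohomology. That case is due to Grosse-Kl\"onne \cite[Theorem 2.4]{GK} in de Rham cohomology. It was extended to non-reduced special fibres by Junger \cite[Th\'eor\`eme 5.1]{Ju}, and proved for motives in equal characteristic zero by Ayoub, Ivorra and Sebag \cite{AIS}.

The last step is descent from the alteration, by a trace argument and induction on the dimension, as in \cite{GK}. Since the alteration only exists \'etale locally, infinitely many spaces enter through \v Cech nerves. We therefore prove that a single $\eps_0$ works for all schemes \'etale over the given one.

\begin{rem}
Boundedness is necessary, since $\log(1+T)$ has infinitely many zeros in the open disc. So is discreteness of the valuation, since a bounded series over $\mathbb C_p$ can have infinitely many zeros.

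For an example that is not algebraizable, follow Whitney and put $f=xy(x-y)(x-\lambda y)(x-\mu y)$, where $\lambda,\mu\in\OO[[z]]$ have reductions algebraically independent over $k$. The ring $A=\OO[[x,y,z]]/(f-\pi)$ is regular, so its generic fibre is smooth. But $A/\pi$ is not a completed local ring of a variety, because the cross-ratios of its tangent cone along the $z$-axis cannot both be algebraic over the function field of a curve.
\end{rem}

Dualizability also gives a comparison with $\ell$-adic cohomology. The endomorphism below need not be proper, nor come from a formal model.

\begin{thmintro}\label{E}
Let $K$ be finite over $\Q_p$, put $C=\mathbb C_p$, and let $X$ be a smooth space as in Theorem~\ref{A}. The Hyodo--Kato cohomology of $X_C$ is finite-dimensional. For every endomorphism $g$ of the rigid space $X_C$ over $C$ and every prime $\ell\neq p$, the two sums
\[\sum_i(-1)^i\Tr\bigl(g\mid H^i_{\dR}(X_C)\bigr),\qquad \sum_i(-1)^i\Tr\bigl(g\mid H^i(X_C,\Q_\ell)\bigr)\]
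are the same rational number. Here $H^i(X_C,\Q_\ell)$ is the inverse limit over quasi-compact open subspaces.
\end{thmintro}

\subsection*{Conventions}

Rigid spaces are viewed as adic spaces, and are separated and of finite dimension. An \emph{alteration} is a proper, surjective, generically finite morphism of integral schemes. We write snc for strict normal crossings. Special algebras are excellent \cite{Va}.

For a rigid space $X$, let $\RigDA(X)$ be the stable $\infty$-category of \'etale motives over $X$ with rational coefficients \cite{Ay,AGV}. For $E\in\RigDA(K)$ we write $E_X$ for its pullback to $X$, and $\Gamma(X,E)$ for the mapping complex from the unit to $E_X$. If $X$ is smooth, then $\Gamma(X,E)$ is the mapping complex from $M(X)$ to $E$. The motive $M(X)$ is the image of the free \'etale sheaf $\Q(X)$ under a functor that preserves colimits. It satisfies $M(X\times X')=M(X)\otimes M(X')$ and $M(X\times\mathbb B^1)=M(X)$. We use the following facts.

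\begin{thm}[\cite{Ay,AGV}]\label{formalism}\leavevmode
\begin{enumerate}
\item The functor $X\mapsto\RigDA(X)$, and hence $X\mapsto\Gamma(X,E)$, satisfies \'etale descent \cite[\S2.3]{AGV}.
\item For a closed immersion $i$ with open complement $j$, there is a triangle $j_\sharp j^*\to\mathrm{id}\to i_*i^*$, and $i^*j_\sharp=0$. If $f$ is locally projective, $f_*$ commutes with base change \cite[\S2.2]{AGV}.
\item If $D$ is a smooth divisor in a smooth space $X$, with normal bundle $\mathcal N$, the cone of $M(X\smallsetminus D)\to M(X)$ is the Thom motive of $\mathcal N$, that is, the cone of the section at infinity $M(D)\to M(\mathbb P(\mathcal N\oplus\OO_D))$.
\item The motive of a smooth quasi-compact space is compact \cite[\S2.4]{AGV}. The compact objects of $\RigDA(K)$ form the thick subcategory generated by Tate twists of smooth projective algebraic varieties, so they are dualizable (\cite[Th\'eor\`eme 2.5.35]{Ay}, \cite{Ve17}). The same holds over $\mathbb C_p$.
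\end{enumerate}
\end{thm}

\begin{thm}[\cite{Ve18}, {\cite[\S4]{LBV}}]\label{real}
There is a $K$-linear object $E_{\dR}\in\RigDA(K)$ such that, for $X$ smooth, $\Gamma(X,E_{\dR})$ computes the overconvergent de Rham cohomology of $X$. On compact motives the corresponding realization is symmetric monoidal and has finite-dimensional total cohomology. The same holds over $\mathbb C_p$.
\end{thm}

For arbitrary $X$ we put $H^i_{\dR}(X)=H^i\Gamma(X,E_{\dR})$. By \ref{formalism}(2), this extends the smooth theory by descent along blow-ups.

\section{The generic fibre and its exhaustion}\label{sec:generic}

Fix a special algebra $A$ and an ideal of definition $J=(g_1,\dots,g_s)$ containing $\pi$. By an \emph{$A$-scheme} we always mean a separated scheme of finite type over $A$. For such a scheme $Y$, the closed subscheme $V(J)\subset Y$ is of finite type over $k$. The $J$-adic completion of $Y$ is a quasi-compact special formal scheme. We denote its generic fibre by $Y_\eta$, and by $Y_\eps\subset Y_\eta$ the subspace where all $|g_i|\le|\pi|^\eps$.

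If $\eps=a/b$, the $\pi$-adic completion $A_\eps$ of $A[g_1^b/\pi^a,\dots,g_s^b/\pi^a]$ is topologically of finite type over $\OO$, and $Y_\eps$ is the Raynaud generic fibre of the $\pi$-adic completion of $Y\otimes_AA_\eps$. The special fibre of this formal scheme lies over $V(J)$. The usual properties of generic fibres (\cite[\S7]{dJ95}, \cite[\S1.9]{Hu}) therefore give the following.

\begin{lem}\label{generic}\leavevmode
\begin{enumerate}
\item The space $Y_\eps$ is quasi-compact, $Y_\eta=\bigcup_\eps Y_\eps$, and $Y\mapsto Y_\eps$ commutes with fibre products.
\item If $Y'\to Y$ is \'etale and its image contains $V(J)$, then $Y'_\eps\to Y_\eps$ is an \'etale cover.
\item If $Y'\to Y$ is proper, then $Y'_\eps$ is the analytification of $Y'$ relative to the morphism of locally ringed spaces $Y_\eps\to Y[1/p]$. In particular $Y_\eta=Y[1/p]^{\an}$ when $Y$ is proper over $A$.
\item A scheme $U$ of finite type over $A[1/p]$ is regular if and only if $U^{\an}$ is smooth.
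\end{enumerate}
\end{lem}

\section{Algebraization of one variable}

In this section and the next, $B$ is a complete Noetherian local domain of dimension $d$, with an injective local homomorphism $\OO\to B$ and with residue field finite over $k$. Any domain that is a finite extension of $B$ has the same properties. We fix a non-zero ideal $I\subset B$. The next two lemmas follow \cite[Exp.~V]{ILO}.

\begin{lem}\label{epp}
After replacing $B$ by a finite extension, and $\OO$ by the ring of integers of a finite extension of $K$ embedded in it, we may assume that $B$ is normal, that $B/\pi B$ is reduced, and that the residue field of $B$ is $k$.
\end{lem}

\begin{proof}
Normalize $B$, and let $\mathfrak p$ be a minimal prime over $\pi$, with residue field $\kappa$. Epp's theorem (\cite{Ep}, \cite[Tag 09F9]{St}) says that if $\bigcap_n\kappa^{p^n}$ is separable algebraic over $k$, then after a finite extension $K'/K$ and normalization, the extensions of discrete valuation rings deduced from $\OO\to B_{\mathfrak p}$ have ramification index $1$.

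We check the hypothesis. The normalization $(B',\mm')$ of $B/\mathfrak p$ is a complete local domain, with coefficient field $k'$ finite over $k$. A non-zero element of $\bigcap_n\kappa^{p^n}$ has valuation zero at every height one prime of $B'$, so it and its $p^n$-th roots are units. After division by an element of $k'$ it lies in $\bigcap_n(1+\mm'^{p^n})=\{1\}$. Thus $\bigcap_n\kappa^{p^n}=k'$.

Since $k$ is perfect, the resulting extensions of index $1$ are regular morphisms, so they keep index $1$ when $K'$ is enlarged. We may therefore take the same $K'$ for all $\mathfrak p$. Replace $B$ by its normalization in a compositum with $K'$. Then $B/\pi'B$ is generically reduced and has no embedded primes, so it is reduced. Finally, by Hensel's lemma, $B$ contains the unramified extension of $\OO'$ with the same residue field as $B$.
\end{proof}

\begin{lem}\label{alg}
Suppose that $d\ge2$ and that $B$ is as in Lemma~\ref{epp}. Put $R_0=\OO[[t_1,\dots,t_{d-2}]]$. There exist
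\begin{enumerate}
\item an integral affine scheme $\CC$ of finite type over $R_0$, with generic fibre of dimension $1$, a point $c\in\CC$, and an isomorphism of $\OO$-algebras $B\cong\widehat\OO_{\CC,c}$;
\item an ideal $I_\CC\subset\OO(\CC)$ such that $I=\gamma I_\CC B$ for some $\gamma\in\operatorname{Frac}(B)^\times$;
\item a non-zero function $f$ on $\CC$ such that $V(\pi I)\subset V(\pi f)$ in $\Spec B$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $B/\pi B$ is complete, reduced and equidimensional of dimension $d-1$. By the Cohen--Gabber theorem \cite[VI, 2.1.1]{ILO}, it is finite and generically \'etale over a subring $k[[t_1,\dots,t_{d-1}]]$; the coefficient field is the given one because $k$ is perfect. Lifting the $t_i$ gives a finite injection $R=\OO[[t_1,\dots,t_{d-1}]]\to B$. The algebra $B_{(\pi)}=B\otimes_RR_{(\pi)}$ is flat over the discrete valuation ring $R_{(\pi)}$, with \'etale closed fibre. Hence $B[1/f_0]$ is \'etale over $R$ for some $f_0\in R\smallsetminus\pi R$.

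The ring $B_{(\pi)}$ is a semilocal Dedekind domain, so $IB_{(\pi)}=aB_{(\pi)}$ for some $a\in I$. Choose $g\in R\smallsetminus\pi R$ with $gI\subset aB$. Then $I'=ga^{-1}I$ is an ideal of $B$ containing $g$. The non-zero ideal $aB\cap R$ contains an element $\pi^mh$ with $h\in R\smallsetminus\pi R$. Put $f=t_{d-1}f_0gh$. Then $f\in I'$, the algebra $B[1/f]$ is \'etale over $R$, and $V(\pi I)\subset V(\pi f)$.

As $f\notin\pi R$, a change of variables and Weierstrass preparation allow us to assume that $f$ is a distinguished polynomial of positive degree in $t=t_{d-1}$ over $R_0$. Let $R^h$ be the henselization of $R_0[t]$ at $(\mm_{R_0},t)$. We have $R_0[t]/f^n=R^h/f^n=R/f^n$, so $R$ is the $f$-adic completion of $R^h$. The pair $(R^h,(f))$ is henselian. By Elkik's theorem \cite[Th\'eor\`eme 5]{El}, base change is therefore an equivalence between finite \'etale algebras over $R^h[1/f]$ and over $R[1/f]$.

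Descend $B[1/f]$ in this way, and let $B^h$ be the integral closure of $R^h$ in the descended algebra. Since $R^h\to R$ is regular, $B^h\otimes_{R^h}R$ is normal, and hence equal to $B$. Thus $B^h$ is a local domain with completion $B$. As $B^h/f=B/f$, the ideal $I'$ is extended from $B^h$.

Finally, $R^h$ is a filtered colimit of \'etale $R_0[t]$-algebras. The finite algebra $B^h$ and its ideal descend to one of them, and $B^h$ is the henselization of the descended algebra at a point $c$. Take for $\CC$ an integral affine neighbourhood of $c$. It is quasi-finite and dominant over $\Spec R_0[t]$, so its generic fibre over $R_0$ has dimension $1$.
\end{proof}

\section{Construction of semistable alterations}

We recall two results of de Jong on curves. A semistable curve is \emph{split} if the irreducible components of its fibres are smooth and geometrically irreducible and their singular points are rational.

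\begin{thm}[de Jong]\label{dejong}\leavevmode
\begin{enumerate}
\item Let $\bar\CC\to S$ be a projective dominant morphism of integral excellent schemes with generic fibre of dimension $1$, and let $F\subsetneq\bar\CC$ be closed. There are compatible projective alterations $S_1\to S$ and $\CC_1\to\bar\CC$ such that $\CC_1\to S_1$ is a split semistable curve, smooth outside a closed subset $D_1\subsetneq S_1$. Moreover the inverse image of $F$ is contained in the union of the inverse image of $D_1$ and finitely many disjoint sections of the smooth locus.
\item Let $S$ be excellent and regular, and consider a split semistable curve over $S$ that is smooth outside an snc divisor. It has a projective modification, centred in the singular locus of its total space, that is regular and is again a split semistable curve, smooth outside the same divisor.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), pass to finite covers to make the generic fibre smooth and geometrically irreducible, and apply \cite[Theorem 2.4]{dJ97} followed by \cite[Theorem 5.8]{dJ96}. Part (2) is \cite[Proposition 3.6]{dJ96}.
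\end{proof}

\begin{prop}\label{alteration}
There are a finite extension $K'/K$ and a projective alteration $Y\to\Spec B$ such that $Y$ is a regular $\OO'$-scheme, the divisor of $\pi'$ is reduced, the ideal $I\OO_Y$ is invertible, and $V(\pi I\OO_Y)$ is the support of an snc divisor.
\end{prop}

\begin{proof}
We use induction on $d$. If $d=1$, then $B$ is finite over $\OO$ and we take its normalization. Let $d\ge2$. We may apply Lemmas \ref{epp} and \ref{alg}. Let $\CC'$ be the blow-up of $I_\CC$, and embed it as an open subscheme of an integral projective scheme $\bar\CC$ over $S=\Spec R_0$. Let $F$ be the closure of $V(\pi f)\subset\CC'$. Theorem \ref{dejong}(1) gives $\CC_1\to S_1$ and $D_1$, and we may assume $S_1$ normal.

Let $R_1$ be the normalization of $R_0$ in the function field of $S_1$. It is a complete local domain of dimension $d-1$. The morphism $S_1\to\Spec R_1$ is projective and birational, so it is the blow-up of a non-zero ideal $I_1$. Let $I_2\neq0$ be the ideal of the image of $D_1$. The induction hypothesis for $(R_1,I_1I_2)$ gives $K'$ and a regular alteration $S_2$, with an snc divisor $D_2$ supported on $V(\pi I_1I_2)$. A factor of an invertible ideal is invertible, so $S_2$ maps to $S_1$. Apply Theorem \ref{dejong}(2) to $\CC_1\times_{S_1}S_2$, and call the result $\CC_2$.

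At a node of a fibre of $\CC_2$, the completed local ring is $\widehat\OO_{S_2,s}[[u,v]]/(uv-h)$, where $h$ is a unit times a monomial in the local equations of the components of $D_2$. Regularity forces $h$ to be the equation of a single component. So the pullback of $D_2$ is a reduced normal crossings divisor. The node generizes to a node over the generic point of that component, and splitness there shows that the branches $u=0$ and $v=0$ belong to distinct irreducible components. The crossings are thus strict. Adding the disjoint sections, which are unaffected by the modification, gives an snc divisor containing the inverse image of $F$. The divisor of $\pi'$ on $\CC_2$ is reduced, because on $S_2$ it is reduced and contained in $D_2$.

Let $\CC_2'\subset\CC_2$ be the inverse image of $\CC'$. It is a projective alteration of $\CC$. As $\CC$ is excellent, $\Spec B\to\CC$ is a regular morphism. Base change along it preserves regularity, reduced divisors and snc divisors. Let $Y$ be a connected component of $\CC_2'\times_\CC\Spec B$ that dominates $\Spec B$. It is a projective alteration of $\Spec B$, and $I\OO_Y=\gamma I_\CC\OO_Y$ is invertible. The support of the Cartier divisor $V(\pi I\OO_Y)$ lies in $V(\pi f)$, so it is a union of components of an snc divisor.
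\end{proof}

\section{Charts over an \'etale neighbourhood}

We return to the notation of Section~\ref{sec:generic}, and prove a precise form of Proposition~\ref{C}.

\begin{defi}
A \emph{chart} is an affine $A$-scheme $V$ with an $\OO$-morphism
\[\varphi\colon V\to Z=\Spec\OO'[x_1,\dots,x_d]/(x_1\cdots x_r-\pi'),\qquad 1\le r\le d,\]
and a monomial $x^b=x_1^{b_1}\cdots x_r^{b_r}$, such that $J\OO_V=x^b\OO_V$ and $\varphi$ is \'etale modulo every power of $x^b$.
\end{defi}

\begin{prop}\label{charts}
Let $Y$ be a normal integral $A$-scheme, flat over $\OO$, and let $y$ be a closed point of $V(J)\subset Y$. There are an integral affine \'etale neighbourhood $U$ of $y$ and a projective alteration $Y'\to U$ such that $Y'$ has an open cover by charts.
\end{prop}

\begin{proof}
The ring $B=\widehat\OO_{Y,y}$ is a normal domain by excellence. Let $d$ be its dimension and $\mm$ its maximal ideal. Proposition~\ref{alteration}, applied to $I=JB$, gives $\tilde Y\to\Spec B$.

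Let $z$ be a closed point of $\tilde Y$. It lies over $\mm$, and its local ring has dimension $d$ by the dimension formula. Choose regular parameters $x_1,\dots,x_d$ with $\pi'=x_1\cdots x_r$, absorbing a unit into $x_1$. The ideal generated by $J$ is invertible and contains $\pi$, so at $z$ it is generated by a monomial $x^b$ in $x_1,\dots,x_r$. These relations hold on an affine neighbourhood $\tilde V$ of $z$ and define $\varphi\colon\tilde V\to Z$. The restriction of $\varphi$ to $\tilde V\otimes B/\mm^2$, which is of finite type over $\OO$, is unramified at $z$. After shrinking $\tilde V$ it is unramified. Finitely many such $\tilde V_\alpha$ cover $\tilde Y$.

Consider the following data: the projective surjective morphism $\tilde Y\to\Spec B$, the open cover, the morphisms $\varphi_\alpha$, and the equalities $J\OO_{\tilde V_\alpha}=x^{b_\alpha}\OO_{\tilde V_\alpha}$. They descend to a finitely presented algebra $\Lambda$ over the henselization $\OO^h_{Y,y}$, equipped with a map $\Lambda\to B$. Excellent henselian local rings have the Artin approximation property (\cite{Po}, \cite[Tag 07QY]{St}). So there is a map $\Lambda\to\OO^h_{Y,y}$ agreeing with the given one modulo $\mm^2$. Pull the data back along it and spread them out over a connected affine \'etale neighbourhood $(U,y)$, which is integral because $Y$ is normal. We obtain a projective surjection $Y''\to U$, an open cover $(V_\alpha)$, and maps $\varphi_\alpha\colon V_\alpha\to Z_\alpha$ with $J\OO_{V_\alpha}=x^{b_\alpha}\OO_{V_\alpha}$. Modulo $\mm_y^2$ these data are the original ones.

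At a closed point $z\in V_\alpha$ over $y$ we have $\mm_y^2\OO_{V_\alpha,z}\subset\mm_z^2$. By Nakayama's lemma, $\mm_z$ is generated by the maximal ideal of $\varphi_\alpha(z)$. So the restriction of $\varphi_\alpha$ to $V(J)$ is unramified along the fibre over $y$. Remove its ramification locus from $V_\alpha$. The new $V_\alpha$ still cover that fibre, and by properness they cover $Y''$ after shrinking $U$.

Let $Y'$ be an irreducible component of $Y''$ that surjects onto $U$, with its reduced structure. Let $z$ be a closed point of $V(J)$ in $Y'\cap V_\alpha$, with image $u\in U$. We have $\dim\OO_{U,u}=d$. Indeed, $U$ is an integral closed subscheme of an affine space over some $\OO\langle\xi\rangle[[T]]$, and in this regular scheme all closed points of $V(\pi,T)$ have the same height. The dimension formula then gives
\[\dim\OO_{Y',z}=d+\operatorname{tr.deg}(Y'/U).\]
On the other hand, $\OO_{Z_\alpha,\varphi_\alpha(z)}$ is regular of dimension $d$, and its maximal ideal generates that of $\OO_{Y',z}$: this holds modulo $J$, and $J$ is generated by $x^{b_\alpha}$.

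It follows that $\OO_{Y',z}$ is regular of dimension $d$. Since such points $z$ exist, the transcendence degree is zero and $Y'\to U$ is an alteration. A local map of regular local rings that sends regular parameters to regular parameters is flat. Thus, modulo any power of $x^{b_\alpha}$, the map $Y'\cap V_\alpha\to Z_\alpha$ is of finite type, and flat and unramified at every closed point. It is therefore \'etale, and the affine open subschemes of the $Y'\cap V_\alpha$ are charts.
\end{proof}

\section{Excision for polyhedral domains}

A \emph{polytope} will be a compact convex subset of $\mathbb R^n$ defined by finitely many inequalities $\sum a_it_i\ge c$ with integer coefficients. For such a polytope $Q$, the corresponding inequalities $|x^a|\le|\pi|^c$ define a quasi-compact open subspace $\T(Q)\subset(\mathbb G_m^{\an})^n$.

\begin{lem}\label{torus}
If $Q$ is non-empty, then $M(\T(Q))\to M((\mathbb G_m^{\an})^n)$ is an isomorphism.
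\end{lem}

\begin{proof}
Let $X$ be smooth, and let $f,g$ be invertible functions on $X$ with $|f|\le|g|$. The space $X\times\mathbb P^1$ is covered by $\{|x|\le|g|\}$ and $\{|x|\ge|f|\}$, both isomorphic to $X\times\mathbb B^1$. It is also covered by the larger subspaces $\{x\neq\infty\}$ and $\{x\neq0\}$, which are increasing unions of relative closed discs. All four have motive $M(X)$. Comparing the two Mayer--Vietoris triangles gives
\begin{equation}\label{annulus}
M(\{|f|\le|x|\le|g|\})\xrightarrow{\sim}M(X\times\mathbb G_m^{\an}).
\end{equation}

Let $\bar Q$ be the projection of $Q$ to $\mathbb R^{n-1}$. By induction on $n$ it suffices to treat the inclusion $\T(Q)\subset\T(\bar Q)\times\mathbb G_m^{\an}$. Cover $\bar Q$ by finitely many polytopes over which the lower and upper boundaries of $Q$ are affine functions with rational coefficients. Over each of them, extract suitable roots of $\pi,x_1,\dots,x_{n-1}$. This gives an \'etale cover of $\T(\bar Q)$ over which the inclusion has the form \eqref{annulus}. The same is then true over each term of its \v Cech nerve, and we conclude by descent.
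\end{proof}

Let $Z=\Spec\OO[x_1,\dots,x_d]/(x_1\cdots x_r-\pi)$. A separated \'etale $Z_k$-scheme $W$ of finite type lifts uniquely to a formal scheme \'etale over the $\pi$-adic completion of $Z$. Put
\[\Delta=\{t\in\mathbb R^r_{\ge0}:\textstyle\sum t_i=1\},\qquad \Delta_\sigma=\{t\in\Delta: t_j=0\text{ for }j\notin\sigma\},\]
where $\sigma$ runs over the non-empty subsets of $\{1,\dots,r\}$. For a polytope $P\subset\Delta$, let $W(P)$ be the inverse image of $\T(P)$ under $(x_1,\dots,x_r)$ in the generic fibre of the lift. We now prove Proposition~\ref{D}.

\begin{thm}\label{excision}
If $P'\subset P$ meet the same faces $\Delta_\sigma$, then $M(W(P'))\to M(W(P))$ is an isomorphism for every $W$.
\end{thm}

\begin{proof}
Let $G(W)$ be the cone of this map. Suppose that $W^0\subset W$ is open, and that $h\colon W'\to W$ is \'etale and is an isomorphism over the reduced complement of $W^0$. We claim that
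\begin{equation}\label{nis}
G(W')/G(h^{-1}W^0)\xrightarrow{\sim}G(W)/G(W^0),
\end{equation}
where the quotients denote cones. Indeed, a geometric point $\Spa(L,L^+)\to W(P)$ that specializes outside $W^0$ has exactly one lift to $W'(P)$, because $L^+/\pi$ is strictly henselian. So the \'etale sheaves $\Q(W'(P))/\Q((h^{-1}W^0)(P))$ and $\Q(W(P))/\Q(W^0(P))$ are isomorphic. The same holds for $P'$, which gives \eqref{nis}.

The scheme $Z_k$ is the disjoint union of the strata
\[Z_\sigma=\{x_i=0\text{ for }i\in\sigma,\ \ x_j\neq0\text{ for }j\le r,\ j\notin\sigma\}.\]
If a family $\Sigma$ of indices $\sigma$ is closed under taking non-empty subsets, the union $Z_\Sigma$ of its strata is open. We show by induction on $|\Sigma|$ that $G(W)=0$ whenever $W$ lies over $Z_\Sigma$. This is clear for $\Sigma$ empty.

Let $\sigma$ be maximal in $\Sigma$. Then $W_\sigma=W\times_{Z_k}Z_\sigma$ is closed in $W$, and $G(W\smallsetminus W_\sigma)=0$ by induction. By \eqref{nis}, any morphism of \'etale $Z_\Sigma$-schemes that is an isomorphism over $Z_\sigma$ induces an isomorphism on $G$.

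The open subset of $Z_k$ where $x_j\ne0$ for all $j\le r$ outside $\sigma$ is contained in $Z_\Sigma$. It equals $Z_\sigma\times N_\sigma$, where $N_\sigma=\{\prod_{i\in\sigma}x_i=0\}\subset\mathbb A^\sigma_k$. Hence $W^1=W_\sigma\times N_\sigma$ is \'etale over $Z_\Sigma$ and has the same restriction to $Z_\sigma$ as $W$. Remove from $W\times_{Z_k}W^1$ the complement of the diagonal in $W_\sigma\times_{Z_\sigma}W_\sigma$, which is a closed subset. The resulting scheme maps to both $W$ and $W^1$, isomorphically over $Z_\sigma$. Therefore $G(W)\cong G(W^1)$.

Let $\mathfrak U$ be the \'etale lift of $W_\sigma$ over the formal scheme $\widehat{\mathbb G}_m^{\,r-|\sigma|}\times\widehat{\mathbb A}^{d-r}$. The lift of $W^1$ is defined in $\mathfrak U\times\widehat{\mathbb A}^\sigma$ by $u\prod_{i\in\sigma}x_i=\pi$, where $u=\prod_{j\le r,\,j\notin\sigma}x_j$ is a unit on $\mathfrak U$. Absorbing $u$ into one coordinate changes no absolute value, and gives
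\[W^1(P)\cong\mathfrak U_\eta\times\T(P\cap\Delta_\sigma),\qquad W^1(P')\cong\mathfrak U_\eta\times\T(P'\cap\Delta_\sigma).\]
Here $\Delta_\sigma$ is embedded in $\mathbb R^{|\sigma|-1}$ by forgetting one coordinate. By hypothesis the two polytopes are both empty or both non-empty. Lemma~\ref{torus} gives $G(W^1)=0$.
\end{proof}

\section{Descent along alterations}

For a closed analytic subspace $N\subset X$, let $\Gamma(X,N;E)$ be the fibre of $\Gamma(X,E)\to\Gamma(N,E)$.

\begin{lem}\label{retract}
Let $f\colon X'\to X$ be a locally projective morphism of rigid spaces that is finite, \'etale and surjective over $X\smallsetminus N$. Then $\Gamma(X,N;E)$ is a retract of $\Gamma(X',f^{-1}N;E)$, naturally in $E$ and compatibly with restriction to open subspaces of $X$.
\end{lem}

\begin{proof}
Write $j\colon V\to X$ for the complement of $N$, write $j'\colon V'\to X'$ for its inverse image, and let $g\colon V'\to V$ be the induced map. Averaging over the fibres gives a section of the map of \'etale sheaves $\Q(V')\to\Q$ on $V$. Since $g_*E_{V'}=\underline{\mathrm{Hom}}(g_\sharp\mathbf 1,E_V)$, the object $E_V$ is a retract of $g_*E_{V'}$.

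By projective base change, $f_*j'_\sharp E_{V'}$ restricts to $g_*E_{V'}$ on $V$ and to zero on $N$. By localization it equals $j_\sharp g_*E_{V'}$. So $j_\sharp E_V$ is a retract of $f_*j'_\sharp E_{V'}$ in $\RigDA(X)$. By localization again, the sections of these two objects over an open subspace are the relative complexes in the statement.
\end{proof}

\begin{defi}
An $A$-scheme $Y$ is \emph{conical} if there is $\eps_0\in(0,1]$ such that
\[\Gamma(W_\delta,E)\longrightarrow\Gamma(W_\eps,E)\]
is an isomorphism for every $A$-scheme $W$ \'etale over $Y$, all rational $0<\delta\le\eps\le\eps_0$, and all $E\in\RigDA(K)$.
\end{defi}

By localization, $\Gamma(X,E)=\Gamma(X_{\mathrm{red}},E)$. Hence $Y$ is conical if and only if the reduced closure of $Y[1/p]$ in $Y$ is conical for the \'etale schemes pulled back from $Y$. In particular, it suffices that this closure be conical.

\begin{lem}\label{conical}\leavevmode
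\begin{enumerate}
\item A chart is conical.
\item If finitely many conical $A$-schemes are \'etale over $Y$ and their images cover $V(J)$, then $Y$ is conical.
\item Let $f\colon Y'\to Y$ be projective, and finite \'etale surjective outside a closed subscheme $N\subset Y$. If $Y'$, $N$ and $N'=f^{-1}N$ are conical, then so is $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $(V,\varphi,b)$ be a chart and let $e$ be the ramification index of $\OO'$ over $\OO$. We show that $\eps_0=1/e$ works. An affine \'etale $V$-scheme is a chart with the same $Z$ and $b$. By \v Cech descent for affine open covers, it is therefore enough to treat $V$ itself.

The reduction of $V$ modulo $x^b$ lifts to an affine \'etale $Z$-scheme $Z'$ \cite[Tag 04D1]{St}. By topological invariance of the \'etale site, $V$ and $Z'$ have the same $x^b$-adic completion. If $W$ is the special fibre of $Z'$ over $\OO'$, we get
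\[V_\eps=W(P_\eps),\qquad P_\eps=\{t\in\Delta:\textstyle\sum b_it_i\ge e\eps\}.\]
For $0<e\eps\le1$, the polytope $P_\eps$ meets $\Delta_\sigma$ exactly when $b_i>0$ for some $i\in\sigma$, because the $b_i$ are integers. This condition does not depend on $\eps$. By Theorem~\ref{excision}, $V_\eps\subset V_\delta$ is an isomorphism on motives over $K'$. Applying the left adjoint of base change from $K$ to $K'$ gives the same over $K$.

(2) Let $U$ be the disjoint union of the given schemes, and let $\eps_0$ be the least of their bounds. For $W$ \'etale over $Y$, every term $W^n$ of the \v Cech nerve of $U\times_YW\to W$ is \'etale over $U$. By Lemma~\ref{generic} and \'etale descent, $\Gamma(W_\eps,E)$ is the totalization of $\Gamma(W^\bullet_\eps,E)$, and likewise for $\delta$. Restriction is an isomorphism on every term, hence on the totalization.

(3) Let $\eps_0$ be the least of the three bounds, and fix $\delta\le\eps\le\eps_0$ and $E$. Write $D(W)$ for the fibre of $\Gamma(W_\delta,E)\to\Gamma(W_\eps,E)$. Let $W$ be \'etale over $Y$. By Lemmas \ref{generic}(3) and \ref{retract}, the fibre of $D(W)\to D(W\times_YN)$ is a retract of the fibre of $D(W\times_YY')\to D(W\times_YN')$. The last three complexes vanish, so $D(W)=0$.
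\end{proof}

\section{The motive of the generic fibre}

We can now prove the main technical result.

\begin{thm}\label{main}
Every $A$-scheme is conical.
\end{thm}

\begin{proof}
We use induction on $\dim Y$, the empty scheme being conical. We may assume that $Y$ is reduced and flat over $\OO$. Its normalization is finite, and is an isomorphism outside a closed subset such that this subset and its inverse image have smaller dimension. By Lemma~\ref{conical}(3) we may assume that $Y$ is normal and integral.

Let $y$ be a closed point of $V(J)$, and take $Y'\to U$ as in Proposition~\ref{charts}. By Lemma~\ref{conical}(1) and (2), $Y'$ is conical. The function field of $U$ has characteristic zero, so $Y'\to U$ is finite \'etale and surjective outside a closed subset $N\subsetneq U$. Since $\dim Y'\le\dim U\le\dim Y$, both $N$ and its inverse image have dimension less than $\dim Y$. They are conical by induction, and Lemma~\ref{conical}(3) shows that $U$ is conical. Finitely many such $U$ cover $V(J)$, so $Y$ is conical by Lemma~\ref{conical}(2).
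\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Choose a finite affine open cover of $\XX$. Its finitely many intersections are of the form $\Spf A$ with $A$ special. Apply Theorem~\ref{main} to each $\Spec A$ and take the least bound $\eps_0$. By descent, $\Gamma(X_\delta,E)\to\Gamma(X_\eps,E)$ is an isomorphism for $\delta\le\eps\le\eps_0$. As $X$ is the increasing union of the open subspaces $X_\delta$, we get
\[\Gamma(X,E)=\varprojlim_\delta\Gamma(X_\delta,E)\xrightarrow{\sim}\Gamma(X_\eps,E).\]
The bound does not depend on $E$. If $X$ is smooth, the Yoneda lemma therefore gives $M(X_\eps)\xrightarrow{\sim}M(X)$.
\end{proof}

\begin{prop}\label{open}
If $U$ is a regular separated scheme of finite type over $A[1/p]$, then $M(U^{\an})$ is compact.
\end{prop}

\begin{proof}
By Nagata's compactification theorem and resolution of singularities for excellent schemes of characteristic zero \cite[Theorem 1.1]{Te}, we can write $U=V\smallsetminus(D_1\cup\dots\cup D_m)$. Here $V$ is regular and proper over $A[1/p]$, and the $D_i$ are regular divisors, possibly disconnected, whose sum is snc. We use induction on $m$, for all such $V$ at once.

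If $m=0$, choose a proper $A$-scheme $Y$ with $Y[1/p]=V$. Then $V^{\an}=Y_\eta$ is smooth. By Theorem~\ref{B} its motive is that of the smooth quasi-compact space $Y_\eps$ for small $\eps$, and so is compact.

If $m>0$, put $U_1=V\smallsetminus(D_2\cup\dots\cup D_m)$ and $D=D_1\cap U_1$, and let $\mathcal N$ be the normal bundle of $D_1$. The induction hypothesis applies to $U_1$, to $D$ and to the restriction of $\mathbb P(\mathcal N\oplus\OO_{D_1})$ to $D$. By Theorem~\ref{formalism}(3), the cone of $M(U^{\an})\to M(U_1^{\an})$ is compact. Hence so is $M(U^{\an})$.
\end{proof}

\section{De Rham cohomology and comparison with $\ell$-adic cohomology}

\begin{proof}[Proof of Theorem~\ref{A}]
Suppose first that $X$ is smooth. Its motive is compact, by Theorem~\ref{B} in the first case and by Proposition~\ref{open} in the second. It is dualizable by Theorem~\ref{formalism}(4), and its de Rham cohomology is finite-dimensional by Theorem~\ref{real}.

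Next let $X=U^{\an}$ be arbitrary, and use induction on $\dim U$. We may assume $U$ reduced. By \cite[Theorem 1.1]{Te}, applied to the irreducible components, there is a projective morphism $U'\to U$ with $U'$ regular that is an isomorphism outside a closed subset $N$, where $N$ and its inverse image $N'$ have smaller dimension. The spaces $U'^{\an}$, $N^{\an}$ and $N'^{\an}$ have finite-dimensional total de Rham cohomology. By Lemma~\ref{retract}, so does $U^{\an}$.

Finally, the generic fibre of $\Spf A$ is $(\Spec A[1/p])^{\an}$. The case of a general $\XX$ follows by Mayer--Vietoris for a finite affine cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
The motive $M=M(X_C)$ is the base change of $M(X)$, so it is compact and dualizable. Write $X_C$ as an increasing union of quasi-compact open subspaces $V_n$. The $M(V_n)$ are compact and their colimit $M$ is compact, so the ind-object $(M(V_n))_n$ is isomorphic to the constant ind-object $M$. For every contravariant realization of compact motives, the cohomology of $M$ is therefore the inverse limit of the cohomology of the $V_n$, compatibly with $g$, and the higher inverse limits vanish.

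We use three realizations. The de Rham realization is that of Theorem~\ref{real}. The $\ell$-adic realization, which is also symmetric monoidal, is constructed in \cite[\S3]{BV}. By \cite{BGV}, Hyodo--Kato cohomology is a realization with coefficients in $\breve\Q_p$ that becomes the de Rham realization over $C$. This proves the first assertion.

It is also shown in \cite{BGV} that $\RigDA(C)$ is equivalent, as a symmetric monoidal category, to the category of rational motives $F$ over $\overline{\mathbb F}_p$ with an ind-nilpotent operator $F\to F(-1)$. Motivic cohomology of a field vanishes in negative weight, so the endomorphism ring of the unit of $\RigDA(C)$ is $\Q$. The categorical trace of $g$ on the dualizable object $M$ is thus a rational number. Symmetric monoidal functors preserve traces, and the trace of an endomorphism of a perfect complex over a field is the alternating sum of its traces on cohomology. Both sums in the statement are therefore equal to this number.
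\end{proof}

\begin{thebibliography}{BGV23}

\bibitem[Ay15]{Ay} J.~Ayoub, \emph{Motifs des vari\'et\'es analytiques rigides}, M\'em. Soc. Math. Fr. 140--141 (2015).

\bibitem[AGV22]{AGV} J.~Ayoub, M.~Gallauer, A.~Vezzani, \emph{The six-functor formalism for rigid analytic motives}, Forum Math. Sigma 10 (2022).

\bibitem[AIS17]{AIS} J.~Ayoub, F.~Ivorra, J.~Sebag, \emph{Motives of rigid analytic tubes and nearby motivic sheaves}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem[BV21]{BV} F.~Bambozzi, A.~Vezzani, \emph{Rigidity for rigid analytic motives}, J. Inst. Math. Jussieu 20 (2021).

\bibitem[Be96]{Be96} V.~Berkovich, \emph{Vanishing cycles for formal schemes. II}, Invent. Math. 125 (1996).

\bibitem[Be15]{Be15} V.~Berkovich, \emph{Finiteness theorems for vanishing cycles of formal schemes}, Israel J. Math. 210 (2015).

\bibitem[BGV23]{BGV} F.~Binda, M.~Gallauer, A.~Vezzani, \emph{Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.

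\bibitem[dJ95]{dJ95} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[dJ97]{dJ97} A.~J.~de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

\bibitem[El73]{El} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. 6 (1973).

\bibitem[Ep73]{Ep} H.~Epp, \emph{Eliminating wild ramification}, Invent. Math. 19 (1973).

\bibitem[GK02]{GK} E.~Grosse-Kl\"onne, \emph{Finiteness of de Rham cohomology in rigid analysis}, Duke Math. J. 113 (2002).

\bibitem[Hu96]{Hu} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[ILO14]{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).

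\bibitem[Ju22]{Ju} D.~Junger, \emph{Cohomologie de de Rham du rev\^etement mod\'er\'e de l'espace de Drinfeld}, arXiv preprint (2022).

\bibitem[LBV23]{LBV} A.-C.~Le Bras, A.~Vezzani, \emph{The de Rham--Fargues--Fontaine cohomology}, Algebra Number Theory 17 (2023).

\bibitem[Ni09]{Ni} J.~Nicaise, \emph{A trace formula for rigid varieties, and motivic Weil generating series for formal schemes}, Math. Ann. 343 (2009).

\bibitem[Po86]{Po} D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

\bibitem[Stacks]{St} The Stacks Project, \url{https://stacks.math.columbia.edu}.

\bibitem[Te08]{Te} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008).

\bibitem[Va76]{Va} P.~Valabrega, \emph{A few theorems on completion of excellent rings}, Nagoya Math. J. 61 (1976).

\bibitem[Ve17]{Ve17} A.~Vezzani, \emph{Effective motives with and without transfers in characteristic $p$}, Adv. Math. 306 (2017).

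\bibitem[Ve18]{Ve18} A.~Vezzani, \emph{The Monsky--Washnitzer and the overconvergent realizations}, Int. Math. Res. Not. (2018).

\end{thebibliography}

\end{document}
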